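# Asymptotic cones of non-uniform lattices remember arithmetic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in ZFC that $SL_3(\mathbb Z)$ has continuum many pairwise non-homeomorphic asymptotic cones, and that it has $2^{2^{\aleph_0}}$ if the Continuum Hypothesis fails. The same holds for every non-uniform irreducible lattice in a semisimple Lie group with a simple factor of real rank at least 2. These finitely presented groups therefore have the largest possible number of asymptotic cones, whether or not the Continuum Hypothesis holds. The proof recovers a ring of nonstandard integers from the topology of the cone.

## 1. Introduction

For a finitely generated group $\Gamma$ and a nonprincipal ultrafilter $D$ on $\mathbb N$, the asymptotic cone $\operatorname{Con}_D(\Gamma)$ is the $D$-ultralimit of the spaces $(\Gamma,d/n)$, where $d$ is a word metric.

### Previous results

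Kramer, Shelah, Tent and Thomas [KSTT] considered uniform lattices in connected semisimple Lie groups with an absolutely simple factor of real rank at least 2. Such a lattice has one cone up to homeomorphism if the Continuum Hypothesis (CH) holds, and $2^{2^{\aleph_0}}$ cones otherwise. They also showed that under CH every finitely generated group has at most $2^{\aleph_0}$ cones.

In ZFC, Druţu and Sapir [DS] constructed a group with $2^{\aleph_0}$ cones, but it is not finitely presented. For finitely presented groups, Olshanskii and Sapir [OS] obtained two cones, and Osin and Ould Houcine [OO] obtained infinitely many. To my knowledge this is the best previous lower bound in ZFC. Sapir [S, Problem 2.1] asks whether, under CH, a finitely presented group can have continuum many cones, and suggests that the problem is due to Gromov.

### New results

Throughout, $G$ is a connected semisimple Lie group with finite centre and no compact factors, having a simple factor of real rank at least 2. That factor need not be absolutely simple. The subgroup $\Gamma<G$ is a **non-uniform irreducible lattice**. It is finitely presented. Examples are $SL_n(\mathcal O_K)$, for $n\ge3$ and $K$ any number field.

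**Theorem A.**

1. In ZFC, $\Gamma$ has at least $2^{\aleph_0}$ pairwise non-homeomorphic asymptotic cones. If CH holds, it has exactly $2^{\aleph_0}$.
2. If CH fails, it has exactly $2^{2^{\aleph_0}}$.

This answers Sapir's problem. It also extends the $\neg$CH half of the main theorem of [KSTT] to all irreducible lattices, and shows that among these the CH half holds precisely for the uniform ones.

Let ${}^*$ denote the ultrapower by $D$, and let $\lambda\in{}^*\mathbb N$ be the class of the sequence $(n)$. Call a nonstandard number, vector or matrix *moderate* if its norm is at most $e^{C\lambda}$ for some standard $C$. Let $\mathbb Z_D\subset{}^*\mathbb Z$ be the ring of moderate integers.

By Margulis arithmeticity [M], $\Gamma$ modulo its centre is commensurable with $\mathbf H(\mathcal O_K)$, where $K$ is a number field and $\mathbf H$ is an adjoint, absolutely simple, $K$-isotropic $K$-group. If $G$ is absolutely simple, then $K=\mathbb Q$. Put $R_D=\mathcal O_K\otimes\mathbb Z_D$.

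**Theorem B.** If $\operatorname{Con}_D(\Gamma)$ and $\operatorname{Con}_{D'}(\Gamma)$ are homeomorphic, then the rings $R_D$ and $R_{D'}$ are isomorphic. If $G$ is absolutely simple, the following are equivalent:

1. the two cones are homeomorphic;
2. they are bi-Lipschitz equivalent;
3. $\mathbb Z_D\cong\mathbb Z_{D'}$.

The cone is a closed subset $Y$ of a Euclidean building $B$. We extend homeomorphisms of $Y$ across $B\setminus Y$ (§§3–4), read off the rational points from the complement (§5), and define the integers in the resulting field (§6).

The use of flats that stay close to the lattice comes from Eskin [E] and Druţu [D]. The local topological argument adapts Kleiner–Leeb [KL]. The definitions in §6 adapt those of Julia Robinson [R1, R2].

## 2. The cone inside a building

### Fields and groups

Write $\|\cdot\|$ for ordinary norms and their nonstandard extensions. For moderate $x$ put
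$$|x|=\exp\operatorname{st}\bigl(\lambda^{-1}\log\|x\|\bigr)\in[0,\infty).$$
The Robinson field $F$ is the ring of moderate elements of ${}^*\mathbb R$ modulo $\{x:|x|=0\}$. It is real closed, and $|\cdot|$ is a non-archimedean absolute value on it, trivial on $\mathbb R$. Let $\mathcal O$ be its valuation ring.

A maximal subfield of the moderate elements containing $\mathbb R$ maps isomorphically onto $F$. We use this section to lift algebraic data from $F$ to ${}^*\mathbb R$. We also use transfer and countable saturation of the ultrapower.

The ring $\mathbb Z_D$ embeds in $F$, and its nonzero elements have absolute value at least 1. Let $\mathbb Q_D$ be its fraction field, and let $K_D=K\otimes\mathbb Q_D\subset{}^*K$.

Embed $\mathbf G=\operatorname{Res}_{K/\mathbb Q}\mathbf H$ in $SL_N$ by the adjoint representation. Quasi-isometric groups have bi-Lipschitz equivalent cones, so we may assume $\Gamma=\mathbf G(\mathbb Z)$. The $\mathbb R$-simple factors $\mathbf G_i$ of $\mathbf G$ correspond to the archimedean completions $K_i$ of $K$. We have
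$$\mathbf G_i(F)=\mathbf H(F_i),\qquad F_i=F\otimes_{\mathbb R}K_i\supset K_D.$$

Let $\mathbf S$ be a maximal $\mathbb R$-split torus of $\mathbf G$, of dimension $r\ge2$, with Weyl group $W$. Let $\mathbf U$ be the unipotent radical of a minimal $\mathbb R$-parabolic subgroup containing $\mathbf S$. As an $\mathbb R$-variety, $\mathbf U$ is the product of the root groups $\mathbf U_\alpha$ for positive non-divisible $\alpha$. We identify $\mathbf U$ with an affine space by the exponential map.

### The building

Let $(B,o)$ be the asymptotic cone of the symmetric space of $G$. We use the following standard facts; see [KL], [KSTT, §2], [KT] and [P].

**(B1)** The space $B$ is a complete CAT(0) Euclidean building of dimension $r$. The group $\mathbf G(F)$ acts transitively by isometries, and the stabilizer of $o$ is $\mathbf G(\mathcal O)$. The apartments are exactly the $r$-flats, and they are the translates of $A_0=\mathbf S(F)o$. The walls of $A_0$ are all hyperplanes parallel to root hyperplanes. The building at infinity is the join of the spherical buildings $\Delta(\mathbf H,F_i)$.

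**(B2)** The group $\mathbf G(F)$ is transitive on pairs consisting of an apartment and a sector in it. The group $\mathbf U(\mathcal O)$ fixes a sector $C_0\subset A_0$ with tip $o$ pointwise, and is transitive on the apartments containing $C_0$. The group $\mathbf U_\alpha(\mathcal O)$ fixes pointwise a half-apartment of $A_0$ whose wall contains $o$. A nontrivial element of $\mathbf U_\alpha(\mathbb R)$ moves all other points of $A_0$ off $A_0$. In particular, each point of $B$ is the intersection of the apartments containing it.

**(B3)** The germs of sectors with tip $y$, called *chambers at $y$*, form a spherical building of type $W$. Its apartments are the germs of apartments of $B$. A sector with tip $y$ and a chamber at $y$ lie in a common apartment.

**(B4)** If a subset of $B$ is homeomorphic to $\mathbb R^r$, its germ at any of its points $y$ is a finite union of chambers at $y$.

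For (B4), the corresponding statement for supports of $r$-dimensional relative homology classes is in [KL, §6.2]. It applies because each interior point $z$ of an embedded closed $r$-ball $Z$ lies in the support of its fundamental class. Indeed, otherwise $\partial Z$ bounds a chain $c$ avoiding $z$. Collapsing everything outside a small disc about $z$ gives a map $Z\cup\operatorname{im}c\to S^r$ of degree one on $Z-c$. Since $B$ has covering dimension $r$ [Kr, Theorem B], this map extends to the contractible space $B$, a contradiction.

### The subset $Y$

Put $Y=\mathbf G(\mathbb Z_D)o$. This is the ultralimit of a $\Gamma$-orbit, so it is closed in $B$. By Lubotzky–Mozes–Raghunathan [LMR], the orbit map of $\Gamma$ is a quasi-isometric embedding. Hence **$\operatorname{Con}_D(\Gamma)$ is bi-Lipschitz equivalent to $Y$**.

Give $\bigwedge^jF^N$ the maximum norm $|\cdot|$. It is the same in every real basis, and it is $\mathbf G(\mathcal O)$-invariant. For $b=go$ put $|w|_b=|g^{-1}w|$. An *integral multivector* is a nonzero element of $\bigwedge^j\mathbb Z_D^N$ with $1\le j\le N$.

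**Lemma 1.** If $b\in Y$, then $|w|_b\ge1$ for every integral multivector $w$. Conversely, if $|w|_b\ge1$ for all nonzero $w\in\mathbb Z_D^N$, then $b\in Y$.

*Proof.* The first assertion is immediate. For the second, reduction theory [B1] gives
$$\mathbf G(\mathbb R)=\Gamma C A^+\Omega.$$
Here $C\subset\mathbf G(\mathbb Q)$ is finite, $\Omega$ is compact, and $A^+$ is the positive chamber of a maximal $\mathbb Q$-split torus, defined by $\alpha(a)\ge1$ for the simple $\mathbb Q$-roots $\alpha$.

Write $b=go$ with $g$ moderate, and decompose $g=\gamma ca\omega$ by transfer. For each simple $\alpha$ choose a standard nonzero rational root vector $w_\alpha$ with $cw_\alpha$ integral. Then
$$g^{-1}\gamma cw_\alpha=\alpha(a)^{-1}\omega^{-1}w_\alpha .$$
Since $\gamma cw_\alpha$ is a nonzero integer vector and $g$ is moderate, $\alpha(a)$ is moderate. Hence so are $a$ and $\gamma$. The hypothesis now gives $|\alpha(a)|=1$ for all simple $\alpha$. Thus $c,a,\omega$ fix $o$, and $b=\gamma o$. ∎

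## 3. Moving sets into $Y$

We use the quantitative nondivergence theorem of Kleinbock and Margulis [KM, Theorem 5.2], applied to polynomials via [BKM, Lemma 3.2].

> **(KM)** Given $m,N,l$, there are $C,\alpha>0$ with the following property. Let $E\subset\mathbb R^m$ be a ball. Let $M(t)$ be an $N\times N$ polynomial matrix of degree at most $l$, invertible on the concentric ball $3^NE$. Let $0<\varepsilon\le\eta\le1/N$, and suppose that $\sup_{t\in E}\|M(t)w\|\ge\eta$ for all nonzero $w\in\bigwedge^j\mathbb Z^N$, $1\le j\le N$. Then the proportion of $t\in E$ for which $M(t)\mathbb Z^N$ contains a nonzero vector shorter than $\varepsilon$ is at most $C(\varepsilon/\eta)^\alpha$.

A *family* is an element $p\in\mathbf G(F[t_1,\dots,t_m][1/q])$, where $q\in\mathcal O[t]$ is a specified polynomial with nonzero reduction to the residue field. Its *domain* is $\{t\in\mathcal O^m:|q(t)|=1\}$. For $b\in B$, consider the condition
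$$\sup_{t\in\operatorname{dom}p}|w|_{p(t)b}\ge1\quad\text{for every integral multivector }w.\tag{$*$}$$
By Lemma 1, **$(*)$ holds whenever $p(t_0)b\in Y$ for some $t_0\in\operatorname{dom}p$**.

**Lemma 2.** Let $p_i$ be countably many families in the same variables, and let $Z_i\subset B$ be separable. Suppose that $(*)$ holds for $p_i$ and each $b\in Z_i$. Then some $t$ in all the domains satisfies $p_i(t)Z_i\subset Y$ for all $i$.

*Proof.* Since $Y$ is closed, we may replace $Z_i$ by a countable dense subset. Repeating families and multiplying them on the right by elements of $\mathbf G(F)$, we may then assume $Z_i=\{o\}$. After replacing $q_i$ by a power, write $p_i^{-1}=M_i/q_i$ with $M_i$ polynomial, and lift to ${}^*\mathbb R$.

By saturation and Lemma 1, it suffices to treat finitely many $i$ and one standard $\delta>0$, and to find $t\in{}^*[-1,1]^m$ with
$$\|q_i(t)\|\ge e^{-\delta\lambda},\qquad \|M_i(t)w\|\ge e^{-\delta\lambda}\quad(0\ne w\in{}^*\mathbb Z^N).$$

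Divide each $q_i$ by its largest coefficient and take standard parts. This gives finitely many nonzero real polynomials. Choose a standard ball $E$ such that the closure of $3^NE$ lies in $[-1,1]^m$ and avoids their zeros. On ${}^*(3^NE)$ we have $|q_i(t)|=1$, and $M_i(t)$ has a moderate inverse.

We claim that
$$\sup_{t\in{}^*E}\|M_i(t)w\|\ge e^{-\delta\lambda/2}$$
for all nonzero $w\in\bigwedge^j{}^*\mathbb Z^N$. If $w$ is not moderate, this follows from the moderate inverse. If $w$ is moderate, $(*)$ and the ultrametric inequality show that the polynomial $M_i(t)w$ has a coefficient of absolute value at least 1. The claim follows because all norms on real polynomials of bounded degree are equivalent.

Apply the transfer of (KM) with $\eta=e^{-\delta\lambda/2}$ and $\varepsilon=e^{-\delta\lambda}$. For each $i$ the bad parameters form an infinitesimal proportion of ${}^*E$, so some $t$ works for all of them. ∎

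Call an apartment $A$ *admissible* if $A\setminus Y$ is bounded.

**Lemma 3.** Every point of $Y$ lies in an apartment contained in $Y$. Every bounded subset of an apartment lies in an admissible apartment.

*Proof.* The real root groups generate $\mathbf G$ as an algebraic group. A finite product of their exponential maps is therefore a dominant polynomial map $p_0:\mathbb A^m\to\mathbf G$, defined over $\mathbb R$, with $p_0(0)=1$ [B2, 2.2]. For $g\in\mathbf G(F)$ and $\varepsilon\in F^\times$, put
$$p(t)=g\,p_0(\varepsilon t),\qquad \nu(w,x)=\sup_{t\in\mathcal O^m}|w|_{p(t)x}\quad(x\in A_0).$$
Regard $A_0$ as a vector space with origin $o$, and write $x=(x_i)$ according to the factors $\mathbf G_i$. Decompose $V=\bigwedge^j\mathbb R^N$ into irreducible $\mathbf G$-modules $V_k$. Let $\pi_i$ be the projection onto the sum of those on which $\mathbf G_i$ acts nontrivially.

We claim that there are $C\ge1$ and $c>0$, independent of $w$ and $x$, such that
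$$C\,\nu(w,x)\ge\max\Bigl(|w|,\ \max_i e^{c\|x_i\|}|\pi_iw|\Bigr),\tag{1}$$
with $C=1$ when $g=\varepsilon=1$.

By Zariski density, each $\gamma\in\mathbf G(\mathbb R)$ acts on $V\otimes F$ as a finite $F$-linear combination of operators $p(t)^{-1}$ with $t\in\mathcal O^m$. When $g=\varepsilon=1$, the coefficients can be taken real. So for $x=so$ with $s\in\mathbf S(F)$,
$$|s^{-1}\gamma w|\le C_\gamma\,\nu(w,x),$$
with $C_\gamma=1$ in that special case.

Let $\mu$ be an $\mathbf S$-weight of $V_k$, with weight projection $\operatorname{pr}_\mu$. By irreducibility, finitely many of the real linear maps $\operatorname{pr}_\mu\circ\gamma$ are jointly injective on $V_k$. As $|\cdot|$ is trivial on $\mathbb R$, the $V_k$-component $w_k$ of $w$ satisfies
$$|\mu(s)|^{-1}|w_k|\le C\,\nu(w,x).$$
The function $x\mapsto\max_\mu\log|\mu(s)|^{-1}$, with $\mu$ ranging over the weights of $V_k$, is convex, positively homogeneous and $W$-invariant. Averaging over $W$ shows that it is nonnegative. Averaging over the Weyl groups of the other factors shows that its value at $x$ is at least its value at $x_i$. If $\mathbf G_i$ acts nontrivially on $V_k$, the latter is at least $c\|x_i\|$, because the Weyl group of $\mathbf G_i$ acts irreducibly. This proves (1).

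Take $g=\varepsilon=1$. Then (1) gives $(*)$ on all of $A_0$, and Lemma 2 gives an apartment $p_0(t)A_0\subset Y$ through $o$. Translating by $\mathbf G(\mathbb Z_D)$ proves the first assertion.

Now let $Z\subset gA_0$ be bounded. Choose $\varepsilon$ so small that $p_0(\varepsilon t)$ fixes $g^{-1}Z$ pointwise for all $t\in\mathcal O^m$. Then every $p(t)A_0$ contains $Z$. By Lemma 2, it suffices to verify $(*)$ for all large $x\in A_0$.

If $w$ is $\mathbf G$-invariant, then $\nu(w,x)=|w|\ge1$. For all other integral multivectors there is a standard constant $\kappa$ with
$$|\pi_iw|\ge|w|^{-\kappa}\quad\text{for every }i.\tag{2}$$
To see this, first take a standard non-invariant integral $w$. It is not killed by $\operatorname{Lie}\mathbf G_i$, since the Galois group permutes the absolutely simple factors of $\mathbf G$ transitively. Fix a basis of $\operatorname{Lie}\mathbf G_i$ consisting of matrices $X$ with real algebraic integer entries. Some $Xw$ is nonzero, and taking the field norm of a nonzero coordinate gives $\|Xw\|\ge c'\|w\|^{-\kappa}$. Transfer and the inequality $|Xw|=|X\pi_iw|\le|\pi_iw|$ give (2).

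If $|w|\ge C$, then $\nu(w,x)\ge1$ by (1). If $|w|<C$, then (1) and (2) give $\nu(w,x)\ge C^{-1-\kappa}\max_ie^{c\|x_i\|}$. This is at least 1 for large $x$, uniformly in $w$. ∎

## 4. Extending homeomorphisms

Primes denote the objects attached to a second ultrafilter $D'$. Fix a homeomorphism $h:Y\to Y'$.

**Lemma 4.** If an apartment germ at $y$ is contained in $Y$, then $h$ maps it onto an apartment germ, and matches the wall germs of the two.

*Proof.* A *disc germ* is the germ at $y$ of a subset of $Y$ that contains $y$ and is homeomorphic to $\mathbb R^r$. By (B4), it is a finite union of chambers.

We first show that if $c\ne c'$ are chambers of a disc germ $Z$, then some disc germ contains $c$ but not $c'$. Write $c$ as the germ of $gC_0$, and put $U=g\mathbf U(\mathcal O)g^{-1}$. By (B2) and (B3), $U$ can move $c'$ into $gA_0$. Using the root group of a wall separating it from $c$, we see that the $U$-orbit of $c'$ is infinite.

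Choose $u_1,\dots,u_n\in U$ with the $u_i^{-1}c'$ distinct and $n$ greater than the number of chambers of $Z$. Each family $u\mapsto u_iu$, for $u\in U$, takes the value 1. So Lemma 2 gives one $u$ with $u_iuZ\subset Y$ for all $i$. These disc germs all contain $c$. At least one omits $c'$, since the chambers $(u_iu)^{-1}c'$ are distinct.

For disc germs $Z_1,\dots,Z_k$, the union of their common chambers is the closure of the interior of $\bigcap Z_i$ in $Z_1$. By what we just proved, the minimal nonempty germs of this form are exactly the chambers occurring in disc germs. This description is topological, so $h$ maps such chambers to chambers. It preserves adjacency, since two chambers are adjacent exactly when their intersection has dimension $r-1$.

The image of an apartment germ therefore consists of $|W|$ chambers, and every panel of each is shared with another. Fix one of these chambers. Following reduced words, we find a member $c_w$ at each Weyl distance $w\in W$ from it. By counting, $c_w$ is unique. Hence $c_w$ and $c_{ws}$ are $s$-adjacent for every simple reflection $s$. So $w\mapsto c_w$ preserves Weyl distance, and its image is an apartment. The induced isomorphism of Coxeter complexes preserves walls. ∎

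Call a homeomorphism between apartments *wall-preserving* if it induces a bijection between their walls.

**Lemma 5.** For each admissible $A$ there is a wall-preserving homeomorphism $\varphi_A$ from $A$ onto an apartment of $B'$ that agrees with $h$ outside a bounded set. If $A\subset Y$, we can take $\varphi_A=h|_A$.

*Proof.* Let $\Omega\subset Y$ be the complement in $A$ of a large closed ball. If $A\subset Y$, take $\Omega=A$.

*The local form of $h$.* By Lemma 4, $h$ maps a small ball about any point of $\Omega$ onto an open subset of an apartment, taking pieces of walls into walls. There are finitely many wall directions, so by continuity parallel pieces go to parallel pieces. Thus there is a bijection $\alpha\mapsto\alpha'$ of roots up to scalars such that locally
$$\alpha'\circ h=f_\alpha\circ\alpha,$$
with $f_\alpha$ continuous and injective.

This bijection preserves linear dependence of triples, which is detected by the dimension of an intersection of walls. For a dependent triple of pairwise non-proportional roots we obtain
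$$f_\gamma(as+bt)=a'f_\alpha(s)+b'f_\beta(t),\qquad aba'b'\ne0,$$
on an open set of $(s,t)$. This is Pexider's equation, so the three functions are locally affine. A root belongs to such a triple exactly when its irreducible factor has rank at least 2.

Write $A=E\times\mathbb R^e$, where $E$ is the product of the factors of rank at least 2. It follows that locally
$$d(hx,hy)^2=Q(x_0-y_0)+\sum_{i=1}^e\bigl(f_i(x_i)-f_i(y_i)\bigr)^2,\tag{3}$$
where $Q$ is a positive definite form on $E$ and the $f_i$ are continuous and strictly increasing.

*Reparametrization.* The form $Q$ is locally constant, hence constant on the connected set $\Omega$. The germ of $f_i$ at $a$, modulo constants, is locally constant along $\Omega\cap\{x_i=a\}$. This set is connected, since $e>0$ implies $r\ge3$.

So these germs come from one function $f_i:\mathbb R\to\mathbb R$, namely arc length along the image of a line in $\Omega$ parallel to the $i$th axis. That line is embedded as a closed subset of the complete space $B'$, so $f_i$ is onto.

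Combine the $f_i$ with a linear map normalizing $Q$. We get a homeomorphism $\psi:A\to\mathbb R^r$ that takes walls to hyperplanes, and for which $j=h\psi^{-1}$ is a local isometry on $\psi(\Omega)$. Local geodesics in a CAT(0) space are geodesics, so $j$ is isometric on every convex subset of $\psi(\Omega)$.

*Filling the hole.* Choose $R$ so that $\psi(\Omega)$ contains the complement of $(-R,R)^r$. Write points as $(s,z)\in\mathbb R\times\mathbb R^{r-1}$, and call $z$ *outer* if $z\notin(-R,R)^{r-1}$.

For outer $z$, the curves $j(\mathbb R\times\{z\})$ are geodesic lines. They are mutually parallel, since $j$ is isometric on $\{s\ge R\}$ and on $\{s\le-R\}$. The union of all lines parallel to them is a convex subset of $B'$ that splits as $\mathbb R\times C$ [BH, II.2.14]. Thus
$$j(s,z)=(s+\beta(z),\zeta(z))$$
for outer $z$. Isometry on $\{s\ge R\}$ forces $\beta$ to be constant, say zero.

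Any other $z$ lies on a segment with outer endpoints $z',z''$. For $|s|\ge R$, the point $j(s,z)$ is the corresponding point of the geodesic from $(s,\zeta(z'))$ to $(s,\zeta(z''))$. So it has the form $(s,\zeta(z))$, with $\zeta(z)$ independent of $s$. Taking $s=R$ shows that $\zeta$ is isometric on $\mathbb R^{r-1}$.

Hence $J(s,z)=(s,\zeta(z))$ is an isometric embedding that agrees with $j$ outside the cube. If $\Omega=A$, simply take $J=j$. By (B1), the image of $J$ is an apartment. Put $\varphi_A=J\psi$. It takes walls to hyperplanes. Every wall is unbounded, so Lemma 4, applied at distant points, shows that $\varphi_A$ is wall-preserving. ∎

**Lemma 6.** If $A_1,A_2$ are admissible and $b\in A_1\cap A_2$, then $\varphi_{A_1}(b)=\varphi_{A_2}(b)$, for any choices in Lemma 5.

*Proof.* **Case 1: the apartments share a half-apartment $H$ containing $b$.** The half-apartments $\varphi_{A_1}(H)$ and $\varphi_{A_2}(H)$ agree outside a bounded set. Since $r\ge2$, taking convex hulls shows that they are equal.

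The homeomorphism $\varphi_{A_2}^{-1}\varphi_{A_1}$ of $H$ permutes the intersections of walls with $H$, and is the identity outside a bounded set. Each such nonempty intersection is unbounded and is determined by its distant part, so each is preserved. The walls through $b$ meet only in $b$, so $b$ is fixed.

**Case 2: the apartments share a chamber at infinity.** By (B2), write
$$b=go,\qquad A_1=gA_0,\qquad A_2=gu_0A_0,\qquad u_0\in\mathbf U(\mathcal O).$$
Let $Z\subset A_0$ be the complement of a ball so large that $gZ$ and $gu_0Z$ lie in $Y$.

Factor $u\in\mathbf U$ into root group elements as $u=u_1\cdots u_n$, and put $u^{(k)}=u_1\cdots u_k$. Consider the polynomial families
$$u\mapsto g\,u^{(k)},\qquad u\mapsto gu_0\,(u_0^{-1}u)^{(k)}\qquad(0\le k\le n).$$
Those of the first kind map $Z$ into $Y$ at $u=1$. Those of the second kind do so at $u=u_0$. By Lemma 2, all do so at one common $u\in\mathbf U(\mathcal O)$.

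Applying these elements to $A_0$ gives two chains of admissible apartments. They start at $A_1$ and $A_2$, and both end at $guA_0$. Consecutive apartments share a half-apartment containing $b$, so Case 1 applies.

**Case 3: the general case.** Write $b=go$, $A_1=gA_0$ and $A_2=gg_0A_0$, with $g_0\in\mathbf G(\mathcal O)$. Choose $Z$ as before, so that $gZ,gg_0Z\subset Y$.

Let $\mathbf P$ be the minimal $\mathbb R$-parabolic subgroup containing $\mathbf S$ and opposite to $\mathbf U$. The big cell $\mathbf{UP}$ is $\{f\ne0\}$ for a matrix coefficient $f\in\mathbb R[\mathbf G]$ with $f(up)=\chi(p)$, where $\chi$ is a character of $\mathbf P$. Let $\pi:\mathbf{UP}\to\mathbf U$ be the projection. Its entries lie in $\mathbb R[\mathbf G][1/f]$. The polynomials $u\mapsto f(g_0^{\pm1}u)$ have nonzero reduction, because any two translates of the big cell meet over the residue field.

Apply Lemma 2 to the family $u'\mapsto gg_0u'$ and the set $Z$, together with the constant family 1, the set $\{o\}$ and the denominator $f(g_0u')$. We obtain $u'\in\mathbf U(\mathcal O)$ with
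$$gg_0u'Z\subset Y,\qquad |f(g_0u')|=1.$$
Write $g_0u'=u''p$ with $u''\in\mathbf U(\mathcal O)$ and $p\in\mathbf P(\mathcal O)$. Then $g_0^{-1}u''=u'p^{-1}$. So the family
$$u\mapsto gg_0\,\pi(g_0^{-1}u)$$
has $u''$ in its domain and maps $Z$ into $Y$ there. The family $u\mapsto gu$ maps $Z$ into $Y$ at $u=1$. Lemma 2 gives a common $u$ for which
$$A_3=guA_0,\qquad A_4=gg_0\,\pi(g_0^{-1}u)A_0$$
are admissible. Both contain $b$. Consecutive members of the sequence $A_1,A_3,A_4,A_2$ share a chamber at infinity; for the middle pair this is because $u\mathbf P=g_0\pi(g_0^{-1}u)\mathbf P$. Case 2 finishes the proof. ∎

**Proposition 7.** The homeomorphism $h$ extends to a bijection $\Phi:B\to B'$ such that $\Phi$ and $\Phi^{-1}$ map apartments onto apartments by wall-preserving homeomorphisms.

*Proof.* Put $\Phi(b)=\varphi_A(b)$ for any admissible $A$ containing $b$. By Lemmas 3, 5 and 6, this is well defined and extends $h$. The apartment $\varphi_A(A)$ is admissible, and $\varphi_A^{-1}$ agrees with $h^{-1}$ outside a bounded set. So the same construction for $h^{-1}$ gives the inverse of $\Phi$.

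Let $A$ be any apartment. Exhaust it by compact convex polytopes bounded by walls, each in the interior of the next. By Lemma 3, $\Phi$ maps each of them homeomorphically onto a convex polytope in an apartment. Hence $\Phi(A)$ is isometric to an open convex subset of $\mathbb R^r$.

Suppose that this subset is proper. Completeness of $B'$ then gives a segment $[a',b']$ with $[a',b')\subset\Phi(A)$ and $b'\notin\Phi(A)$. This segment lies in an admissible apartment, so $\Phi^{-1}$ is continuous on it. That contradicts the closedness of $A$.

Thus $\Phi(A)$ is an $r$-flat. The map $\Phi|_A$ is a wall-preserving homeomorphism, as one checks on the polytopes. The same argument applies to $\Phi^{-1}$. ∎

## 5. Recovering the field $K_D$

The map $\Phi$ takes sectors and their faces to sectors and their faces. It therefore induces an isomorphism of the buildings at infinity; compare [KSTT, §2].

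Number the factors so that $\mathbf G_1$ has real rank at least 2. The isomorphism carries the irreducible join factor $\Delta(\mathbf H,F_1)$ onto some $\Delta(\mathbf H,F'_i)$.

By Tits [T, Theorem 5.8], in characteristic zero an isomorphism between the buildings of adjoint absolutely simple groups of relative rank at least 2 is induced by a field isomorphism followed by an isomorphism of algebraic groups. Denote the field isomorphism and the resulting group isomorphism by
$$\sigma:F_1\to F'_i,\qquad\theta:\mathbf H(F_1)\to\mathbf H(F'_i).$$

For $g\in\mathbf H(F_1)=\mathbf G_1(F)$, the bijection $\theta(g)^{-1}\Phi g\Phi^{-1}$ permutes the apartments of $B'$ and acts trivially at infinity. So it preserves each apartment, and by (B2) it is the identity. Thus
$$\Phi g=\theta(g)\Phi,\qquad\Phi(Y)=Y'.\tag{4}$$

For an $F_1$-parabolic subgroup $P$ of $\mathbf H$, let $P^+\le\mathbf H(F_1)$ be generated by the $F_1$-points of the unipotent radicals of all minimal $F_1$-parabolic subgroups contained in $P$.

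**Lemma 8.** Some $P^+$-orbit in $B$ misses $Y$ if and only if $P$ lies in a proper $K_D$-parabolic subgroup of $\mathbf H$.

*Proof.* Restriction of scalars identifies the $K_D$-parabolic subgroups $Q$ of $\mathbf H$ with the $\mathbb Q_D$-parabolic subgroups $\widehat Q$ of $\mathbf G$.

Suppose $P\subset Q$ with $Q$ proper. Let $w$ be an integral multivector spanning the top exterior power of the Lie algebra of the unipotent radical of $\widehat Q$. The group $\widehat Q(F)$ scales $w$ by an unbounded character, so $|w|_b<1$ for some $b$. The group $P^+$ is generated by unipotent elements of $\widehat Q(F)$, so it fixes $w$. By Lemma 1, $P^+b$ misses $Y$.

Conversely, suppose that $P^+go$ misses $Y$. A finite product of exponential maps gives a polynomial map $p:F^m\to P^+$ with $p(0)=1$ and Zariski dense image [B2, 2.2]. By Lemma 2, condition $(*)$ fails at $go$ for each family $t\mapsto p(e^{n\lambda}t)$, $n\in\mathbb N$. So there are integral multivectors $w_n$ with
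$$|g^{-1}p(t)^{-1}w_n|<1\quad\text{whenever }|t|\le e^n.$$
Infinitely many of them have the same degree $j$.

Lift $g$ and $p$ to ${}^*\mathbb R$. By saturation, there is a nonzero $w\in\bigwedge^j{}^*\mathbb Z^N$ such that, for every standard $n\ge1$,
$$\|g^{-1}p(t)^{-1}w\|\le1/n\quad\text{whenever }\|t\|\le e^{n\lambda}.$$
Taking $t=0$ shows that $g^{-1}w$ is infinitesimal, so $w$ is moderate. The polynomial $g^{-1}p(t)^{-1}w$ is bounded on $F^m$, hence constant. So $P^+$ fixes $w$.

Let $f$ be a homogeneous $\mathbf G$-invariant polynomial of positive degree with integer coefficients. Then $f(w)=f(g^{-1}w)$ is an infinitesimal element of ${}^*\mathbb Z$, and hence zero. Thus $0$ lies in the Zariski closure of $\mathbf Gw$.

By Kempf [Ke, Corollary 3.5 and Theorem 4.2], the stabilizer of such a nonzero vector, for a semisimple group over a perfect field, lies in a proper parabolic subgroup defined over that field. Taking the field to be $\mathbb Q_D$, we get $P^+\subset Q(F_1)$ for a proper $K_D$-parabolic $Q$.

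By the Bruhat decomposition, an $F_1$-parabolic containing the unipotent radical of a minimal $F_1$-parabolic contains that minimal parabolic. The minimal parabolics in $P$ generate $P$, so $P\subset Q$. ∎

**Proposition 9.** We have $\sigma(K_D)=K_{D'}$.

*Proof.* Let $\mathcal M$ be the set of maximal proper $K_D$-parabolic subgroups of $\mathbf H$. It is nonempty, as $\mathbf H$ is $K$-isotropic. By (4) and Lemma 8, $\theta$ maps $\mathcal M$ onto $\mathcal M'$.

The stabilizer of the set $\mathcal M$ in $\mathbf H(F_1)$ is $\mathbf H(K_D)$. Indeed, suppose that $g$ stabilizes it, and let $\tau\in\operatorname{Aut}(\overline{F_1}/K_D)$. Then $g^{-1}\tau(g)$ normalizes every member of $\mathcal M$, so it lies in their intersection. That intersection is a proper algebraic subgroup normalized by the Zariski dense group $\mathbf H(K_D)$, so it is trivial. Hence $\tau(g)=g$ for all $\tau$.

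It follows that $\theta(\mathbf H(K_D))=\mathbf H(K_{D'})$. Since
$$\operatorname{tr}\operatorname{Ad}\theta(g)=\sigma(\operatorname{tr}\operatorname{Ad}g),$$
it remains to show that the adjoint traces of $\mathbf H(K_D)$ generate $K_D$.

By Jacobson–Morozov there is a nontrivial $K$-homomorphism $SL_2\to\mathbf H$. The image of a matrix of trace $t$ has adjoint trace $T(t)$, for a fixed nonconstant $T\in\mathbb Z[t]$. A suitable iterated finite difference of $T$ has degree one. So the field generated by $T(K_D)$ is $K_D$. ∎

## 6. Recovering the integers

The field $K_D$ is not an elementary substructure of ${}^*K$, so we must control the sizes of the parameters in all definitions. Put $d=[K:\mathbb Q]$, and measure sizes in a fixed integral basis. Note that $R_D=K_D\cap{}^*\mathcal O_K$.

**Lemma 10.** Every field isomorphism $K_D\to K_{D'}$ maps $R_D$ onto $R_{D'}$.

*Proof.* Fix a standard odd integer $k>2d$. For $a,b,c\in K_D$ with $ab\ne0$, let $X(a,b,c)$ be the set of $t\in K_D$ for which
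$$ax^2+by^2-abz^2-(t^{2k}+c)w^2\tag{5}$$
is isotropic over $K_D$. Call such a set $X$ *stable* if $0\in X$ and $X+\mathcal O_K\subset X$. The ring $\mathcal O_K$ is the set of algebraic integers in $K_D$, so isomorphisms preserve stable sets. We show that $R_D$ is their intersection.

An isotropic quadratic form over $\mathcal O_K$ in four variables has a nonzero integral zero whose size is polynomially bounded in terms of its coefficients (Cassels [C], Raghavan [Ra]). Hence (5) is isotropic over $K_D$ if and only if it is isotropic over ${}^*K$. So $X(a,b,c)$ is the intersection of $K_D$ with an internal set.

If $X$ is stable, internal induction therefore gives $x+n\omega\in X$ for all $x\in X$, $\omega\in\mathcal O_K$ and $0\le n\in\mathbb Z_D$. Thus $R_D\subset X$.

For the converse, we first work in $K$. Let $\mathfrak p$ be a prime above the rational prime $p$. The quaternion division algebra over $K_{\mathfrak p}$ has the form $(a,b)$, with $a,b\in\mathcal O_K$ of $\mathfrak p$-valuation 0 or 1. Changing $a,b$ modulo $4p^2$ preserves their square classes at $\mathfrak p$. So we may take them of size $O(p^2)$, with $a$ totally positive.

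Let $\Sigma$ be the set of places where $(a,b)$ ramifies. It contains $\mathfrak p$ and consists of finite primes dividing $2ab$. By the Chinese remainder theorem, choose $\pi\in\mathcal O_K$ of valuation exactly 1 at each prime dividing $2ab$. Reducing modulo $N_{K/\mathbb Q}(2ab)^2$, we may assume that its size is polynomial in $p$. Put $c=\pi^{-k}$.

By Hasse–Minkowski, (5) is isotropic over $K$ exactly when $t^{2k}+c$ is zero or is a nonsquare at every $\mathfrak q\in\Sigma$. For $\mathfrak q\in\Sigma$ there are two possibilities:

- If $v_{\mathfrak q}(t)\ge0$, then $t^{2k}+c$ has odd valuation $-k$, so it is a nonsquare.
- If $v_{\mathfrak q}(t)<0$, then $v_{\mathfrak q}(c/t^{2k})\ge k>2v_{\mathfrak q}(2)$, so $t^{2k}+c$ is a nonzero square.

Thus (5) is isotropic exactly when $t$ is integral at all primes in $\Sigma$.

Now let $t\in K_D\setminus R_D$. It has negative valuation at some internal prime $\mathfrak p$. The rational prime below $\mathfrak p$ divides a moderate denominator of $t$, so it is moderate. Transferring the construction gives $a,b,c\in K_D$ for which $X(a,b,c)$ is stable and omits $t$. ∎

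### Proof of Theorem B

The first assertion follows from Proposition 9 and Lemma 10. It remains to prove (3)⇒(2) when $K=\mathbb Q$.

A ring isomorphism $\sigma:\mathbb Z_D\to\mathbb Z_{D'}$ preserves order, by the four-square theorem. The standard powers of $2^\lambda$ are cofinal in $\mathbb Z_D$, so $|\sigma(2^\lambda)|>1$. Comparing standard powers of a positive integer $x$ with those of $2^\lambda$ gives
$$\log|\sigma(x)|=\kappa\log|x|$$
for a constant $\kappa>0$.

For $\gamma,\delta\in\mathbf G(\mathbb Z_D)$, the distance $d(\gamma o,\delta o)$ lies within fixed multiplicative constants of $\log|\gamma^{-1}\delta|$. Hence $\gamma o\mapsto\sigma(\gamma)o'$ is a well-defined bi-Lipschitz bijection $Y\to Y'$. ∎

To count cones we need one more lemma. For $K=\mathbb Q$ it is immediate: take $J_D$ to be the nonnegative part of $\mathbb Z_D$.

**Lemma 11.** One can assign to each $D$ an initial segment $J_D$ of ${}^*\mathbb N$, closed under addition and multiplication and with $\lambda\in J_D\subset\mathbb Z_D$, so that every ring isomorphism $R_D\to R_{D'}$ maps $J_D$ onto $J_{D'}$.

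*Proof.* For $f,g,u\in\mathcal O_K$ with $f\ne0$, put
$$S(f,g,u)=\{t\in\mathcal O_K:\ t(t+1)\cdots(t+d)\mid f,\quad (g-t)\mid u\}.$$
The first condition bounds the values at $0,\dots,d$ of the monic polynomial $N_{K/\mathbb Q}(X+t)$ by $\|N_{K/\mathbb Q}f\|$. By interpolation, all conjugates of $t$ have size $O(\|N_{K/\mathbb Q}f\|)$. In particular, $S(f,g,u)$ is finite.

Call such a set $S$ a *coded interval* if $1\in S$ and $t-1\in S$ for every $t\in S\setminus\{1\}$. By finiteness, a coded interval equals $\{1,\dots,n\}$ for some $n$.

For large $n$, the set $\{1,\dots,n\}$ is coded by
$$f=(n+d)!,\qquad g=2^{n^3},\qquad u=\prod_{i=1}^n(g-i).$$
It is clearly contained in $S(f,g,u)$. If $t$ were another element, then $g-t$ would divide the nonzero number $\prod_{i=1}^n(t-i)$. All conjugates of this product have size at most $2^{O(n^2\log n)}$, whereas those of $g-t$ have size at least $g/2$. Taking norms gives a contradiction. Note that all three parameters are at most $2^{n^4}$.

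Now make the same definitions in $R_D$. Divisibility in $R_D$ agrees with divisibility in ${}^*\mathcal O_K$. For moderate parameters, the bound above shows that all solutions in ${}^*\mathcal O_K$ are moderate. So by transfer, coded intervals of $R_D$ are intervals $[1,n]$ of ${}^*\mathbb N$, and $n=\lfloor\lambda^{1/4}\rfloor$ occurs.

Let $J_D$ be the semiring generated by $0$ and all coded intervals. It is an initial segment, by base-$n$ expansion, and it contains $\lambda$. Its definition uses only the ring structure of $R_D$. ∎

### Proof of Theorem A

By Theorem B and Lemma 11, the semiring $J_D$ is an invariant of the homeomorphism type of $\operatorname{Con}_D(\Gamma)$. Its order is definable from addition.

**Part 1.** Define $T(0)=1$ and $T(m+1)=2^{T(m)}$. The graph of $T$ is definable by a bounded arithmetic formula. Indeed, this is true of exponentiation [HP, Chapter V, §3], and for large $m$ the sequence $T(0),\dots,T(m-3)$ has a Gödel $\beta$-function code bounded by $T(m)$. Bounded formulas are absolute between $J_D$ and ${}^*\mathbb N$.

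Let $z$ be a profinite integer. Choose an increasing sequence $(m_k)$ with $m_k\equiv z\pmod{k!}$, and a nonprincipal ultrafilter $D=D_z$ containing $\{T(2m_k):k\in\mathbb N\}$. Then
$$\lambda=T(2\mu),$$
where $\mu\in{}^*\mathbb N$ is congruent to $z$ modulo every standard positive integer.

We have $T(2\mu)=\lambda\in J_D$, whereas $T(2\mu+2)=2^{2^\lambda}$ is not moderate. Hence $\mu$ is the largest $m\in J_D$ for which $T(2m)$ exists in $J_D$. Isomorphisms preserve this element and its residues modulo standard integers.

So $J_{D_z}$ determines $z$, and the $2^{\aleph_0}$ cones $\operatorname{Con}_{D_z}(\Gamma)$, $z\in\widehat{\mathbb Z}$, are pairwise non-homeomorphic. The upper bound under CH is [KSTT, Theorem 1.10].

**Part 2.** Suppose that CH fails. By [KSTT, Theorem 3.3], there are $2^{2^{\aleph_0}}$ nonprincipal ultrafilters such that no two of the corresponding linear orders ${}^*\mathbb N\setminus\mathbb N$ have isomorphic nonempty initial segments. Since $J_D\setminus\mathbb N$ is such an initial segment, the corresponding cones are pairwise non-homeomorphic. There are only $2^{2^{\aleph_0}}$ ultrafilters on $\mathbb N$, so this count is exact. ∎
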